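\documentclass[11pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Prob}[1]{\mathbb P\left[#1\right]}
\newcommand{\one}{\mathbf 1}

\title{Dirac meets Nash-Williams:\\ a spectral condition for clique decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A minimum degree that forces a $K_q$-decomposition of an $n$-vertex graph must be $(1-O(1/q))n$. We show that the parameter which really needs to be $O(n/q)$ is the spectral radius of the complement. For every $\varepsilon>0$ there exists $c>0$, independent of $q$, such that every large $K_q$-divisible graph with minimum degree at least $(1/2+\varepsilon)n$, whose complement has spectral radius at most $cn/q$, admits a $K_q$-decomposition.

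The fractional version holds uniformly in $q$ and $n$, and it has a converse. Consequently, for every graph $G$ above the Dirac threshold, we determine up to a constant factor the largest $q$ such that all spanning supergraphs of $G$ are fractionally $K_q$-decomposable. For large $q$ and minimum degree close to $n$, any $c<1/2$ works in the fractional statement. This improves the constant $1/100$ in Montgomery's bound on the $K_q$-decomposition threshold to $1/2-o(1)$. The proof rests on a random greedy process whose output clique contains every edge with exactly the same probability.
\end{abstract}

\section{Introduction}

A \emph{$K_q$-decomposition} of a graph $G$ is a partition of its edges into copies of $K_q$. If one exists, then $G$ is \emph{$K_q$-divisible}: $\binom q2$ divides $e(G)$ and $q-1$ divides every degree. A \emph{fractional $K_q$-decomposition} gives non-negative weights to the copies of $K_q$ in $G$ so that every edge receives total weight $1$. Extremal design theory asks which sets of pairs may be deleted from $K_n$ without destroying these decompositions.

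This question is usually posed in terms of minimum degree, and the answer then has the form $(1-\Theta(1/q))n$. For large $q$ this is very restrictive, since a single vertex with $n/100$ non-neighbors takes a graph outside the scope of the theory. Our aim is to answer the question for individual graphs, up to a constant factor that does not depend on $q$.

For an $n$-vertex graph $G$ with adjacency matrix $A_G$, let $\lambda(G)$ be the largest eigenvalue of $J-A_G$, where $J$ is the all-ones matrix. Thus $\lambda(G)-1$ is the spectral radius of the complement $\overline G$. We have $\lambda(G)\le n-\delta(G)$, with equality for regular graphs, but $\lambda(G)$ can be far smaller. Our main result is as follows.

\begin{thm}\label{thm:main}
For every $\varepsilon>0$ there exists $c>0$ such that the following holds for every integer $q\ge3$ and all $n\ge n_0(q,\varepsilon)$. Every $K_q$-divisible graph $G$ on $n$ vertices with
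\[
\delta(G)\ge\Big(\frac12+\varepsilon\Big)n\qquad\text{and}\qquad\lambda(G)\le\frac{cn}{q}
\]
admits a $K_q$-decomposition.
\end{thm}

Note the order of the quantifiers: $c$ does not depend on $q$. The underlying fractional statement needs no lower bound on $n$, and its spectral hypothesis is necessary as well as sufficient.

\begin{thm}\label{thm:char}
For every $\varepsilon>0$ there exists $c>0$ such that the following holds for all $q\ge3$ and all $n$-vertex graphs $G$ with $\delta(G)\ge(1/2+\varepsilon)n$.
\begin{enumerate}
\item If $\lambda(G)\le cn/q$, then every graph $G'$ with $G\subseteq G'\subseteq K_n$ has a fractional $K_q$-decomposition.
\item If every such $G'$ has a fractional $K_q$-decomposition, then $\lambda(G)\le 4n/q$.
\end{enumerate}
\end{thm}

Lower bounds on the minimum degree, on degree sums, on the degree sequence or on the number of edges are all preserved when edges are added. By (ii), any sufficient condition with this property implies $\lambda(G)=O(n/q)$. So, above the Dirac threshold and up to the constant factor, (i) is the weakest possible condition of its kind.

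The constant $1/2$ in (i) is optimal. Indeed, fix an edge $xy$ of $K_n$, split the other vertices into two nearly equal parts, and delete the edges from $x$ to the first part and from $y$ to the second. The resulting graph has minimum degree about $n/2$ and $\lambda\le1+\sqrt n$, but $xy$ lies in no triangle.

The spectral radius of a graph $H$ is at most $\sqrt{2e(H)}$, and also at most $\max_{xy\in E(H)}\sqrt{d_H(x)d_H(y)}$ (see~\cite{BZ}). Hence Theorem~\ref{thm:main} has the following combinatorial consequence.

\begin{cor}\label{cor:edges}
For every $\varepsilon>0$ there exists $c>0$ such that, for every $q\ge3$, every sufficiently large $K_q$-divisible graph $G$ on $n$ vertices with $\delta(G)\ge(1/2+\varepsilon)n$ admits a $K_q$-decomposition, provided that either
\[
e(\overline G)\le\frac{cn^2}{q^2}\qquad\text{or}\qquad d_{\overline G}(x)\,d_{\overline G}(y)\le\frac{cn^2}{q^2}\quad\text{for all }xy\in E(\overline G).
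\]
\end{cor}

\subsection{History of the Clique Decomposition Threshold}

Let $\delta^*_{K_q}$ be the infimum of all $d$ such that every large $n$-vertex graph with minimum degree at least $dn$ has a fractional $K_q$-decomposition. Nash-Williams conjectured in 1970 that minimum degree $3n/4$ forces a triangle decomposition of a large $K_3$-divisible graph. Barber, K\"uhn, Lo, and Osthus~\cite{BKLO} reduced the asymptotic conjecture to its fractional form, and Delcourt and Postle~\cite{DP26} proved the conjecture in 2026.

For general $q$, Glock, K\"uhn, Lo, Montgomery, and Osthus~\cite{GKLMO} showed that minimum degree $(\max\{\delta^*_{K_q},1-\frac1{q+1}\}+\varepsilon)n$ suffices. In their paper on the ``Erd\H{o}s meets Nash-Williams'' Conjecture, Delcourt, Henderson, Lesgourgues, and Postle obtained a high girth analogue. Here the \emph{girth} of a $K_q$-decomposition is the least $i\ge2$ such that some $i$ of its cliques span at most $(q-2)i+2$ vertices.

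\begin{thm}[\cite{ENW}]\label{thm:ENW}
For all $g,q\ge3$ and $\varepsilon>0$, every sufficiently large $K_q$-divisible graph on $n$ vertices with minimum degree at least $(\max\{\delta^*_{K_q},1-\frac1{2q-2}\}+\varepsilon)n$ has a $K_q$-decomposition of girth at least $g$.
\end{thm}

Both results leave $\delta^*_{K_q}$ to be determined. Following work of Yuster~\cite{Yuster} and of Barber, K\"uhn, Lo, Montgomery, and Osthus~\cite{BKLMO}, Montgomery~\cite{Mont} proved $\delta^*_{K_q}\le1-\frac1{100q}$ for $q\geq 4$. This is the best upper bound that we know of in the literature. In the other direction, Delcourt, Henderson, Lesgourgues, and Postle~\cite{Beyond} disproved the conjectured value $1-\frac1{q+1}$, showing that $\delta^*_{K_q}\ge1-(2\sqrt2-2+o(1))/q$ as $q\to\infty$.

\subsection{On the Value of the Constant}

When the minimum degree is a sufficiently large fixed fraction of $n$, our argument gives an explicit constant.

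\begin{thm}\label{thm:half}
For every $\varepsilon>0$ there exist $\eta>0$ and $q_0$ such that, for all $q\ge q_0$, every $n$-vertex graph $G$ with $\delta(G)\ge(1-\eta)n$ and $\lambda(G)\le(1/2-\varepsilon)n/q$ has a fractional $K_q$-decomposition.
\end{thm}

Since $\lambda(G)\le n-\delta(G)$, Theorems~\ref{thm:half} and~\ref{thm:ENW} immediately yield the following.

\begin{cor}\label{cor:girth}
We have $\delta^*_{K_q}\le1-(1/2-o(1))/q$. Moreover, for every $\varepsilon>0$, every $q\geq q_0(\varepsilon)$ and every $g$, each sufficiently large $K_q$-divisible graph on $n$ vertices with minimum degree at least $(1-(1/2-\varepsilon)/q)n$ has a $K_q$-decomposition of girth at least $g$.
\end{cor}

We do not determine the optimal constant. In particular, we leave open the question from~\cite{Beyond} of whether it equals $2\sqrt2-2\approx0.828$.

\subsection{On the Novelty of Our Proof}

The new ingredient is a random greedy process that samples a clique with prescribed vertex and pair probabilities. Finding a random set with given first and second moments is known in statistical physics as the realizability problem; see Kuna, Lebowitz, and Speer~\cite{KLS} for low-density existence results and earlier references. For decompositions we need two further features. Some vertices may have linearly many non-neighbors, and the random set must be large even when we condition on any given pair. Our process has both.

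Several surrounding ideas are borrowed. Reweighting so as to preserve expectations is in the spirit of Johansson's coloring argument~\cite{Joh} and Eldan's stochastic localization~\cite{Eldan}. Linear duality was applied to fractional decompositions by Garaschuk~\cite{Gar} and is central to~\cite{DP26}. We remove small errors by perturbing the target edge weights, an idea also used in~\cite{ENW}, where it is attributed to Montgomery. The converse in Theorem~\ref{thm:char} is a variant of the Gram matrix proof of Fisher's inequality. Finally, the passage to exact decompositions adapts the covering argument of~\cite{BKLO}.

\section{Proof Overview}

Up to scaling, a fractional decomposition is a random clique that contains all edges with equal probability. It is enough for this clique to have \emph{at least} $q$ vertices, since larger cliques have fractional $K_q$-decompositions. We proceed in four steps.

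\begin{enumerate}[label=(\arabic*)]
\item Select vertices at random, each time discarding the non-neighbors of the selected vertex. Two vertices with a common non-neighbor tend to be discarded together. We cancel this correlation exactly by letting a fractional conflict grow between them.
\item Control the growth of the conflicts. We select each vertex $x$ at a speed $\varphi_x$ obtained from the resolvent of the conflict matrix. With these speeds, new conflicts never appear faster than old ones decay. The spectral hypothesis is what guarantees that the speeds exist.
\item Show that, given any edge in the clique, the clique is rarely small. A separation argument then eliminates the small cliques entirely.
\item Convert the fractional decomposition into a packing that covers all edges outside a small set $U$ of high-degree vertices, and apply a minimum degree theorem inside $U$.
\end{enumerate}

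\subsection{Outline of Rest of Paper}

Section~\ref{s:process} defines and analyzes the process. In Section~\ref{s:frac} we prove Theorems~\ref{thm:char} and~\ref{thm:half}. In Section~\ref{s:finish} we deduce Theorem~\ref{thm:main}. Section~\ref{s:conc} lists open problems.

\section{The Compensated Greedy Process}\label{s:process}

Throughout this section we fix a set $V$ of size $n$, a real $p>0$, and a symmetric matrix $W^0\in[0,1]^{V\times V}$ with all diagonal entries equal to $1$. We regard $W^0_{xy}$ as the strength of the conflict between $x$ and $y$. We also fix \emph{speeds} $\varphi_x\ge1$, and we assume that
\begin{equation}\label{eq:speed}
\ell^0_x:=p\sum_{y\in V}W^0_{xy}\varphi_y<\frac{\varphi_x}{2}\qquad\text{for all }x\in V.
\end{equation}

\subsection{The Process and its Invariant}

\begin{definition}[Compensated Greedy Process]
A \emph{state} consists of a set $I\subseteq V$, masses $m_x\ge0$ for $x\in V$, and a symmetric matrix $W\in[0,1]^{V\times V}$ with unit diagonal. In a given state, write
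\[
\nu_x:=\varphi_xm_x,\qquad \ell_x:=\sum_zW_{xz}\nu_z,\qquad h_{xy}:=\sum_zW_{xz}W_{yz}\nu_z.
\]
Initially $I=\emptyset$, $W=W^0$, and $m_x=p$ for all $x$. Each vertex $z$ is \emph{selected} at rate $\nu_z$. When this happens, $z$ is added to $I$ and every $m_x$ is replaced by $m_x(1-W_{xz})$. Between selections the state evolves according to
\begin{equation}\label{eq:flow}
\dot m_x=-(\varphi_x-\ell_x)m_x,\qquad \dot W_{xy}=(1-W_{xy})h_{xy}.
\end{equation}
\end{definition}

The equations preserve the conditions $m_x\ge0$, $W_{xy}\in[0,1]$ and $W_{xx}=1$. A selected vertex has mass $0$ from then on.

\begin{lem}[Invariant]\label{lem:inv}
For any finite sequence of selections, made at arbitrary times, the state is defined for all $t\geq 0$ and satisfies
\[
\ell_x(t)\le\ell_x^0\qquad\text{and}\qquad m_x(t)\le pe^{-\varphi_xt/2}\qquad\text{for all }x\in V.
\]
\end{lem}

\begin{proof}
A selection increases no $m_x$ and no $\ell_x$. Between selections, we use the identity $\sum_yh_{xy}\nu_y=\sum_zW_{xz}\nu_z\ell_z$ to obtain
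\[
\dot\ell_x=\sum_y(1-W_{xy})h_{xy}\nu_y-\sum_zW_{xz}(\varphi_z-\ell_z)\nu_z
\le\sum_zW_{xz}\nu_z(2\ell_z-\varphi_z).
\]
Thus every $\ell_x$ is non-increasing for as long as $\ell_z\le\varphi_z/2$ holds for all $z$. These inequalities are strict at time $0$ by~\eqref{eq:speed}, so they hold throughout. It follows that $\dot m_x\le-\varphi_xm_x/2$. In particular the solution of~\eqref{eq:flow} stays bounded, and hence exists for all time.
\end{proof}

Lemma~\ref{lem:inv} lets us construct the process explicitly. Let $\Pi$ be a Poisson point process of unit intensity on
\[
\Omega:=\{(z,t,u): z\in V,\ t\ge0,\ 0\le u<p\varphi_ze^{-\varphi_zt/2}\}.
\]
A point $(z,t,u)\in\Pi$ causes $z$ to be selected at time $t$ if and only if $u<\nu_z(t-)$. The part $\Omega_z$ of $\Omega$ with first coordinate $z$ has measure $2p$, so $\Pi$ is almost surely finite. We write $I_\infty$ for the final value of $I$.

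\subsection{Exact Moments}

\begin{lem}[Moments]\label{lem:mom}
For all distinct $x,y\in V$ and all $S\subseteq V$,
\[
\Prob{x\in I_\infty}=p,\qquad\Prob{x,y\in I_\infty}=p^2(1-W^0_{xy}),\qquad\Prob{S\subseteq I_\infty}\le(2p)^{|S|}.
\]
\end{lem}

\begin{proof}
If $S\subseteq I_\infty$, then $\Pi$ meets $\Omega_z$ for every $z\in S$. These events are independent, which gives the last bound. For the two equalities, define
\[
Y_x:=\one_{x\in I}+m_x,\qquad Y_{xy}:=Y_xY_y-m_xm_yW_{xy}.
\]
Both are bounded. We claim that both are martingales. It suffices to check that in every state, the derivative along~\eqref{eq:flow} cancels the expected rate of change due to selections.

If $x\in I$, then $Y_x$ remains equal to $1$. Otherwise selections contribute $\nu_x-m_x\ell_x=(\varphi_x-\ell_x)m_x$, which cancels $\dot m_x$.

If $x\in I$, then $Y_{xy}=Y_y$ from then on, and symmetrically if $y\in I$. So assume that $x,y\notin I$. Then $Y_{xy}=m_xm_y(1-W_{xy})$, and by~\eqref{eq:flow} its derivative is
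\[
-(\varphi_x+\varphi_y-\ell_x-\ell_y+h_{xy})\,Y_{xy}.
\]
Selecting $z$ changes its value to
\[
Y_{xy}(1-W_{xz})(1-W_{yz})+\one_{z=x}\,m_y(1-W_{xy})+\one_{z=y}\,m_x(1-W_{xy}).
\]
Subtracting $Y_{xy}$, multiplying by $\nu_z$ and summing over $z$ gives $(-\ell_x-\ell_y+h_{xy}+\varphi_x+\varphi_y)Y_{xy}$. This proves the claim.

All masses tend to $0$ by Lemma~\ref{lem:inv}. Hence $Y_x$ and $Y_{xy}$ converge to the indicators of $x\in I_\infty$ and of $x,y\in I_\infty$. Their initial values are $p$ and $p^2(1-W^0_{xy})$, as required.
\end{proof}

\subsection{The Size of the Output}

The expected size of $I_\infty$ is $pn$. We need a lower tail estimate that holds on the event that a given pair is selected.

\begin{lem}[Size]\label{lem:size}
Let $b>0$, and set
\[
D:=\max_z\ell^0_z,\qquad B:=\{z\in V:\ell^0_z>b\},\qquad v:=2p\sum_z\big(1+(\ell_z^0)^2\big).
\]
Then, for all distinct $x,y\in V$,
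\[
\Prob{x,y\in I_\infty\text{ and }|I_\infty|<pn-2D-2b-1}\le4p^2\left(2p|B|+\Big(\frac{ev}{2b^2}\Big)^2\right).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:mom} we may assume that $2p|B|\le1$ and $v<2b^2$. Let $\mathcal E$ be the event that $|I_\infty|<pn-2D-2b-1$. The probability in question is at most
\[
\mathbb E\big[\,|\Pi\cap\Omega_x|\cdot|\Pi\cap\Omega_y|\cdot\one_{\mathcal E}\big]
=\int_{\Omega_x}\int_{\Omega_y}\Prob{\mathcal E\text{ holds for }\Pi\cup\{\omega,\omega'\}}\,d\omega'\,d\omega,
\]
where the equality is the Mecke equation (see~\cite[Chapter~4]{LP}). The domain of integration has measure $4p^2$. So fix $\omega$ and $\omega'$, and run the process using $\Pi\cup\{\omega,\omega'\}$. Lemma~\ref{lem:inv} still applies, and the points of $\Pi$ still select $z$ at rate $\nu_z$.

Let $Z:=|I|+\sum_um_u$ and $k_z:=\sum_uW_{zu}m_u$. Since all speeds are at least $1$, we have $0\le k_z\le\ell_z\le\ell^0_z$. Selecting $z$ changes $Z$ by $1-k_z$. Between selections,
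\[
\dot Z=-\sum_u(\varphi_u-\ell_u)m_u=-\sum_z\nu_z(1-k_z).
\]
Let $M_t$ be the total change in $Z$ up to time $t$ caused by points of $\Pi$ selecting vertices outside $B$, minus $\int_0^t\sum_{z\notin B}\nu_z(1-k_z)\,ds$. Then $M$ is a martingale whose jumps are at least $-b$. Moreover $\int_0^\infty\nu_z\,dt\le2p$ for each $z$, so
\begin{equation}\label{eq:qv}
\int_0^\infty\sum_{z\notin B}\nu_z(1-k_z)^2\,dt\le v.
\end{equation}

We apply the exponential method, as in Freedman's inequality~\cite{Freedman}. Let $f(u):=e^u-1-u$. For every $\tau>0$,
\[
\exp\Big(-\tau M_t-\int_0^t\sum_{z\notin B}\nu_z\,f\big(\tau(k_z-1)\big)\,ds\Big)
\]
is a non-negative local martingale starting at $1$. Since $f(u)/u^2$ is increasing, $f(\tau(k_z-1))\le(k_z-1)^2e^{\tau b}/b^2$ for $z\notin B$. Hence~\eqref{eq:qv} gives $\mathbb E[e^{-\tau M_\infty}]\le\exp(ve^{\tau b}/b^2)$. Choosing $\tau$ with $e^{\tau b}=2b^2/v$, we obtain
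\[
\Prob{M_\infty\le-2b}\le\Big(\frac{ev}{2b^2}\Big)^2.
\]

With probability at least $1-2p|B|$, the set $\Pi$ avoids $\bigcup_{z\in B}\Omega_z$. Suppose that this happens and that $M_\infty>-2b$. Each of $\omega,\omega'$ decreases $Z$ by at most $D$. The terms of $\dot Z$ with $z\in B$ decrease it by at most $2p|B|\le1$ in total. All other changes are recorded by $M$. Therefore $|I_\infty|=Z_\infty\ge pn-2D-1-2b$, and $\mathcal E$ fails.
\end{proof}

\section{Fractional Decompositions}\label{s:frac}

\subsection{A General Criterion}

We say that a fractional $K_q$-decomposition is \emph{$s$-light} if, for every triangle, the copies of $K_q$ containing it have total weight at most $s$. Both of our fractional existence results follow from the next proposition.

\begin{proposition}\label{prop:crit}
Let $G$ be an $n$-vertex graph and let $q\ge3$. Let $Q\ge1$ and $\sigma,\kappa,\alpha,\rho>0$ be reals with
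\[
\frac{Q\lambda(G)}n+\sigma\le\alpha<\frac12\qquad\text{and}\qquad1-\frac{\delta(G)}n+\frac\sigma Q\le\rho.
\]
Set $\gamma:=\alpha/(1-2\alpha)$ and $\rho':=\rho+2\gamma\sqrt\rho$. Let $\beta:=0$ if $\rho'\le\kappa$, and let $\beta:=2\gamma^2/\kappa^2$ otherwise. Suppose that
\[
\text{\rm(a)}\quad q+1\le(1-2\rho'-2\kappa)Q,\qquad\qquad\text{\rm(b)}\quad4\beta+\frac{4e^2(1+\gamma^2)^2}{\kappa^4Q}\le\sigma.
\]
Then $G$ has a $(16Q/n)$-light fractional $K_q$-decomposition.
\end{proposition}

\begin{proof}
Let $p:=Q/n$ and $\theta:=\sigma/Q\le1/2$. For a weighting $\mu$ of cliques and a vertex set $S$, let $\partial\mu(S)$ be the total weight of the cliques containing $S$. Let $\mathcal P$ be the set of non-negative weightings $\mu$ of the cliques of $G$ with at least $q$ vertices, such that the total weight is at most $1$ and $\partial\mu(S)\le8p^3$ for every triangle $S$. This set is compact and convex.

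We claim that some $\mu\in\mathcal P$ satisfies $\partial\mu(xy)=(1-\theta)p^2$ for every $xy\in E(G)$. Suppose not. By the separating hyperplane theorem, there exists $w:E(G)\to\mathbb R$ such that
\begin{equation}\label{eq:sep}
\sum_{xy\in E(G)}w(xy)\big(\partial\mu(xy)-(1-\theta)p^2\big)>0\qquad\text{for all }\mu\in\mathcal P.
\end{equation}
Define $W^0_{xy}$ to be $1$ if $x=y$ or $xy\notin E(G)$, to be $\theta$ if $xy\in E(G)$ and $w(xy)>0$, and to be $0$ otherwise.

The matrix $T:=pW^0$ has entries in $[0,p]$ and row sums at most $\rho Q$. Its operator norm is at most $p(\lambda(G)+\theta n)\le\alpha<1/2$. We may therefore define speeds by
\[
\varphi:=\sum_{j\ge0}(2T)^j\one.
\]
Then $\varphi_x\ge1$ for all $x$, and $\ell^0=T\varphi=(\varphi-\one)/2$. So~\eqref{eq:speed} holds. Summing the geometric series gives $\|\ell^0\|_2\le\gamma\sqrt n$, that is,
\begin{equation}\label{eq:l2}
p\sum_z(\ell^0_z)^2\le\gamma^2Q.
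\end{equation}
Also $\ell^0=T\one+2T\ell^0$. By the Cauchy--Schwarz inequality and~\eqref{eq:l2}, every $z$ satisfies
\[
\ell_z^0\le\rho Q+2\Big(\sum_uT_{zu}\Big)^{1/2}\Big(\sum_uT_{zu}(\ell^0_u)^2\Big)^{1/2}\le\rho Q+2\sqrt{\rho Q}\cdot\gamma\sqrt Q=\rho'Q.
\]

Run the compensated greedy process with these data. By Lemma~\ref{lem:mom}, $I_\infty$ is almost surely a clique of $G$. Apply Lemma~\ref{lem:size} with $b:=\kappa Q$. The estimates above give $D\le\rho'Q$, $v\le2(1+\gamma^2)Q$ and $2p|B|\le\beta/Q$. Hence, by (a) and (b),
\[
\Prob{x,y\in I_\infty\text{ and }|I_\infty|<q}\le\theta p^2\qquad\text{for all distinct }x,y.
\]
For each clique $K$ with at least $q$ vertices, let $\mu(K):=\Prob{I_\infty=K}$. By Lemma~\ref{lem:mom}, $\mu\in\mathcal P$. If $w(xy)>0$, then $\partial\mu(xy)\le(1-\theta)p^2$. If $w(xy)\le0$, then $\partial\mu(xy)\ge p^2-\theta p^2$. Thus every term in~\eqref{eq:sep} is non-positive. This contradiction proves the claim.

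Take $\mu$ as in the claim and divide it by $(1-\theta)p^2$. Every edge now has weight $1$, and every triangle has weight at most $16p$. Replace each clique of order $k$ and weight $a$ by all of its copies of $K_q$, each with weight $a/\binom{k-2}{q-2}$. This preserves the weight on every edge, and it multiplies the contribution of that clique to each triangle by $(q-2)/(k-2)\le1$.
\end{proof}

\subsection{Choosing the Parameters}

\begin{lem}\label{lem:dirac}
For every $\varepsilon\in(0,1/2)$ there exist $c,C>0$ such that, for all $q\ge3$, every $n$-vertex graph $G$ with $\delta(G)\ge(1/2+\varepsilon)n$ and $\lambda(G)\le cn/q$ has a $(Cq/n)$-light fractional $K_q$-decomposition.
\end{lem}

\begin{proof}
Let $\kappa:=\varepsilon/8$ and $\sigma:=\kappa^2/200$. Let $K$ be large in terms of $\varepsilon$, and set $c:=\sigma/K$ and $C:=16K$. We apply Proposition~\ref{prop:crit} with $Q:=Kq$, $\alpha:=2\sigma$ and $\rho:=1/2-\varepsilon+\sigma$.

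We have $\gamma\le3\sigma$, and so $\rho'\le1/2-\varepsilon+7\sigma\le(1-\varepsilon)/2$. Thus $1-2\rho'-2\kappa\ge3\varepsilon/4$, and (a) holds for large $K$. Moreover $4\beta\le72\sigma^2/\kappa^2\le\sigma/2$, so (b) also holds for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
We may assume that $\varepsilon<1/2$. Set
\[
Q:=(1+\varepsilon)q,\qquad\sigma:=\frac\varepsilon4,\qquad\alpha:=\frac12-\frac\varepsilon4,\qquad\kappa:=\frac\varepsilon{10},\qquad\rho:=\eta+\frac\sigma Q.
\]
Then $Q\lambda(G)/n+\sigma\le\alpha$ and $\gamma\le1/\varepsilon$. If $\eta$ is small and $q_0$ is large, then $\rho'\le\kappa$. Hence $\beta=0$, and (b) holds for large $q_0$. Finally,
\[
(1-2\rho'-2\kappa)Q\ge(1-2\varepsilon/5)(1+\varepsilon)q\ge(1+2\varepsilon/5)q\ge q+1.
\]
So (a) holds, and Proposition~\ref{prop:crit} applies.
\end{proof}

\subsection{The Converse}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
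Adding edges does not decrease the minimum degree and does not increase $\lambda$. So (i) follows from Lemma~\ref{lem:dirac}.

For (ii), suppose first that a graph $G'$ on $n$ vertices has a fractional $K_q$-decomposition $\psi$. For every unit vector $f\in\mathbb R^{V(G')}$,
\begin{equation}\label{eq:gram}
0\le\sum_K\psi(K)\Big(\sum_{x\in V(K)}f_x\Big)^2=f^{\mathsf T}A_{G'}f+\sum_x\frac{d_{G'}(x)}{q-1}f_x^2\le f^{\mathsf T}A_{G'}f+\frac{n-1}{q-1}.
\end{equation}
Now let $g$ be a unit eigenvector of $A_{\overline G}$ with eigenvalue $\lambda(G)-1$. Choose independent uniform signs $s_x\in\{-1,1\}$, and let $f_x:=s_xg_x$. Obtain $G'$ from $G$ by adding every missing edge $xy$ with $s_x\ne s_y$.

For distinct $x,y$, the expectation of $s_xs_y(A_{G'})_{xy}$ is $0$ if $xy\in E(G)$, and is $-1/2$ otherwise. Therefore $\mathbb E[f^{\mathsf T}A_{G'}f]=-(\lambda(G)-1)/2$. By hypothesis,~\eqref{eq:gram} holds for every outcome. Also $q\le n$, since $K_n$ has a fractional $K_q$-decomposition. We conclude that
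\[
\lambda(G)\le1+\frac{2(n-1)}{q-1}\le\frac{4n}q.\qedhere
\]
\end{proof}

\section{Finishing - Proof of Theorem~\ref{thm:main}}\label{s:finish}

We need three known results. The first follows from~\cite{GKLMO} and~\cite{Mont} for $q\ge4$, and from~\cite{BKLO} and~\cite{Dross} for $q=3$.

\begin{thm}\label{thm:mindeg}
For every $q\ge3$, every sufficiently large $K_q$-divisible graph on $N$ vertices with minimum degree at least $(1-\frac1{200q})N$ has a $K_q$-decomposition.
\end{thm}

\begin{thm}[Hajnal and Szemer\'edi~\cite{HS}]\label{thm:HS}
If $r$ divides $N$, then every $N$-vertex graph with minimum degree at least $(1-1/r)N$ has a $K_r$-factor.
\end{thm}

\begin{thm}[Ehard, Glock, and Joos~\cite{EGJ}]\label{thm:EGJ}
For every $r\ge2$ there exists $a>0$ such that the following holds for all large $\Delta$. Let $\mathcal H$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1/2}$, and at most $\exp(\Delta^{a^2})$ edges. Let $\mathcal F$ be a family of at most $\exp(\Delta^{a^2})$ subsets of $E(\mathcal H)$, each of size at least $\Delta^{3/2}$. Then $\mathcal H$ has a matching $M$ with $|M\cap F|=(1\pm\Delta^{-a})|F|/\Delta$ for all $F\in\mathcal F$.
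\end{thm}

In the rest of this section $q$ is fixed, and asymptotic notation refers to $n\to\infty$.

\begin{lem}\label{lem:nibble}
Let $G$ be an $n$-vertex graph with $\delta(G)\ge n/2$ that has an $O(1/n)$-light fractional $K_q$-decomposition $\psi$. Then $G$ has a $K_q$-packing whose uncovered edges form a graph of maximum degree $o(n)$.
\end{lem}

\begin{proof}
Keep each copy $K$ of $K_q$ independently with probability $\sqrt n\,\psi(K)=o(1)$. The kept copies form a $\binom q2$-uniform hypergraph $\mathcal H$ on vertex set $E(G)$. Every degree in $\mathcal H$ has mean $\sqrt n$. Two distinct edges of $G$ span at least three vertices, so every codegree has mean $O(n^{-1/2})$. By the Chernoff bound, we may fix an outcome in which all degrees are $(1\pm n^{-1/5})\sqrt n$ and all codegrees are at most $\log^2n$.

Let $F_x$ be the set of kept copies containing the vertex $x$. Then $|F_x|=(1\pm o(1))d_G(x)\sqrt n/(q-1)$. Apply Theorem~\ref{thm:EGJ} to the sets $F_x$, with $\Delta:=(1+n^{-1/5})\sqrt n$. The resulting matching is a $K_q$-packing that covers $(1-o(1))d_G(x)$ edges at every vertex $x$.
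\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\varepsilon<1/2$. Let $c_0$ be the constant $c$ given by Lemma~\ref{lem:dirac} for $\varepsilon/2$, and let $c:=\min\{c_0/2,\varepsilon^2/1000\}$. Given $q$, choose constants with $1/n\ll\xi\ll\mu\ll c,1/q$. Throughout, we count a vertex as one of its own non-neighbors.

\medskip\noindent\textbf{Step 1: Reserves.}
Let $V_0$ be the set of vertices with at most $\varepsilon n/(1000q)$ non-neighbors. Since
\[
\sum_x(n-d_G(x))=\one^{\mathsf T}(J-A_G)\one\le\lambda(G)n\le cn^2/q,
\]
at most $\varepsilon n$ vertices lie outside $V_0$. So every vertex has at least $n/2$ neighbors in $V_0$, and every two vertices have at least $\varepsilon n$ common neighbors in $V_0$.

Form $U$ by including each vertex of $V_0$ independently with probability $\mu$, and let $X:=V(G)\setminus U$. Form $R$ by including each edge of $G$ between $X$ and $U$ independently with probability $\xi$. By the Chernoff bound, we may fix an outcome such that the following hold for all $u\in U$ and all distinct $x,y\in X$.
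\begin{enumerate}[label=(R\arabic*)]
\item $\mu n/3\le|U|\le2\mu n$, and $u$ has at most $\mu n/(1000q)$ non-neighbors in $U$.
\item $\Delta(R)\le2\xi n$ and $|N_R(x)|\ge\mu\xi n/3$, and $u$ has at most $\mu\xi n/(1000q)$ non-neighbors in $N_R(x)$.
\item $\varepsilon\mu\xi^2n/2\le|N_R(x)\cap N_R(y)|\le2\mu\xi^2n$, and $u$ has at most $\varepsilon\mu\xi^2n/(500q)$ non-neighbors in $N_R(x)\cap N_R(y)$.
\end{enumerate}

\noindent\textbf{Step 2: An approximate decomposition.}
Obtain $G'$ from $G$ by deleting the edges of $G[U]$ and of $R$. The deleted graph has maximum degree at most $2(\mu+\xi)n$. Hence
\[
\delta(G')\ge(1+\varepsilon)n/2\qquad\text{and}\qquad\lambda(G')\le\lambda(G)+2(\mu+\xi)n\le c_0n/q.
\]
By Lemmas~\ref{lem:dirac} and~\ref{lem:nibble}, $G'$ has a $K_q$-packing whose uncovered graph $L$ satisfies $\Delta(L)\le\zeta n$, for some $\zeta=o(1)$ with $\zeta>0$.

\medskip\noindent\textbf{Step 3: Covering the edges inside $X$.}
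We cover the edges $xy$ of $L[X]$ one at a time. For each, we choose $q-2$ vertices of $N_R(x)\cap N_R(y)$ that extend $xy$ to a clique of uncovered edges. We avoid every vertex that has already been chosen at least $\sqrt\zeta\,n$ times.

At any moment, at most $q\sqrt\zeta\,n=o(n)$ vertices are avoided for this reason, and the edges used in this step form a graph of maximum degree $o(n)$. Pick the $q-2$ vertices greedily. By (R3), each choice excludes at most $\varepsilon\mu\xi^2n/500+o(n)$ of the at least $\varepsilon\mu\xi^2n/2$ candidates. So the procedure succeeds, and all edges of $G[X]$ are now covered.

\medskip\noindent\textbf{Step 4: Covering the edges between $X$ and $U$.}
For $x\in X$, let $N_x\subseteq U$ be the set of vertices joined to $x$ by uncovered edges. Since $G$ is $K_q$-divisible, $q-1$ divides $|N_x|$. The set $N_x$ differs from $N_R(x)$ in $o(n)$ vertices. So $|N_x|\ge\mu\xi n/4$, and $|N_x\cap N_y|\le3\mu\xi^2n$ for $x\neq y$. Each $u\in U$ lies in at most $\Delta(R)+\Delta(L)\le3\xi n$ of the sets $N_x$.

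It suffices to find edge-disjoint $K_{q-1}$-factors on the sets $N_x$, using only uncovered edges of $G[U]$. We treat the vertices of $X$ in turn. Let $F$ denote the union of the factors chosen so far. On reaching $x$, we abort if $\Delta(F[N_x])>|N_x|/(4q)$.

Suppose that we do not abort. By (R2), each vertex of $N_x$ is joined by uncovered edges to all but at most $|N_x|/(2q)$ vertices of $N_x$. Let $k:=\lfloor\mu\xi n/(8q^2)\rfloor$. Removing $k$ factors lowers each degree by at most $qk\le|N_x|/(2q)$. Hence repeated application of Theorem~\ref{thm:HS} yields $k$ edge-disjoint $K_{q-1}$-factors on $N_x$. We choose one of them uniformly at random.

To bound the probability of aborting, fix $x\in X$ and $u\in N_x$, and consider an earlier vertex $y$ with $u\in N_y$. Given the history, the factor chosen for $y$ contains an edge from $u$ to $N_x$ with probability at most $|N_x\cap N_y|/k\le25q^2\xi$. There are at most $3\xi n$ such vertices $y$. By comparison with a binomial distribution, with probability $1-e^{-\Omega(n)}$ at most $100q^2\xi^2n$ of their factors contain such an edge. In that case the degree of $u$ in $F[N_x]$ is at most
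\[
100q^3\xi^2n\le\frac{\mu\xi n}{16q}\le\frac{|N_x|}{4q}.
\]
By a union bound over $x$ and $u$, some outcome never aborts. Adding $x$ to each clique of its factor covers all remaining edges between $X$ and $U$.

\medskip\noindent\textbf{Step 5: Decomposing the rest.}
The uncovered edges now lie inside $U$, and they form a $K_q$-divisible graph. Steps 3 and 4 used at most $3q\xi n+o(n)$ edges of $G[U]$ at each vertex. By (R1), the uncovered graph has minimum degree at least $(1-\frac1{200q})|U|$. Theorem~\ref{thm:mindeg} decomposes it, which completes the $K_q$-decomposition of $G$.
\end{proof}

\section{Concluding Remarks}\label{s:conc}

The main problem left open is the optimal constant in Theorem~\ref{thm:half}. It is at most $2\sqrt2-2$ by the constructions of~\cite{Beyond}. The value $1/2$ arises in Lemma~\ref{lem:inv}, whose proof gains nothing from the conflicts that disappear when a vertex is selected. Exploiting this should lead to an improvement, and we expect the known constructions to be extremal even under the spectral hypothesis.

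\begin{conj}
Theorem~\ref{thm:half} holds with $2\sqrt2-2$ in place of $1/2$. In particular, $q(1-\delta^*_{K_q})\to2\sqrt2-2$ as $q\to\infty$.
\end{conj}

We also expect that the decomposition in Theorem~\ref{thm:main} can be taken to have arbitrarily large girth. Lemma~\ref{lem:dirac} provides a fractional starting point, but the absorbers and girth boosters of~\cite{ENW} are embedded using the minimum degree of the whole graph. They would have to be combined with a high girth version of the covering steps in Section~\ref{s:finish}.

Finally, it would be interesting to find a parameter that plays the role of $\lambda(G)$ for clique decompositions of hypergraphs.

\end{document}
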